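\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\arccot}{arccot}
\DeclareMathOperator*{\osc}{osc}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Detached Shocks for Full Euler Equations]
{Detached Shocks for the Full Euler Equations at Every Supersonic Speed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a uniform supersonic stream meeting a symmetric blunt wedge, for
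the two-dimensional steady full Euler equations. For every adiabatic exponent,
every incoming Mach number greater than one, and every blunt wedge with
half-angle below the detachment angle, we construct a global solution with a
detached shock at any sufficiently large stand-off distance. The shock is
strictly convex, and the flow behind it is rotational, uniformly subsonic, and
stagnates only at the nose. Above the detachment angle no such flow exists. We
also construct bodies with a prescribed nose whose bow shock tends to any given
weak transonic oblique shock. The proof couples the elliptic system for the
pressure and the flow angle with a single equation for the stream function,
which stays uniformly elliptic at the stagnation point.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns bow shocks in a polytropic gas obeying the two-dimensional
steady full Euler equations
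\begin{equation}\label{euler}
\left\{\begin{aligned}
&\nabla\cdot\mm=0,\\
&\nabla\cdot\Big(\frac{\mm\otimes\mm}{\rho}\Big)+\nabla p=0,\\
&\nabla\cdot(\mm B)=0.
\end{aligned}\right.
\end{equation}
The unknown $U=(\mm,p,\rho)$ consists of momentum, pressure and density, and
$\gamma>1$ is the adiabatic exponent. The Bernoulli function, the Mach number
and the total pressure are
\[
B=\frac{|\mm|^2}{2\rho^2}+\frac{\gamma p}{(\gamma-1)\rho},\qquad
M=\frac{|\mm|}{\sqrt{\gamma p\rho}},\qquad
P=p\Big(1+\frac{\gamma-1}{2}M^2\Big)^{\frac{\gamma}{\gamma-1}}.
\]
For fixed $B$, the total pressure is a decreasing function of the entropy.

A blunt body in a supersonic stream is preceded by a curved, detached shock;
see \cite{cofr,gud}. To our knowledge, the existence theorems in the literature
all concern potential flow. Chen, Christoforou and Jegdi\'c \cite{ccj} treated
a sharp wedge in a bounded domain. Bae and Xiang \cite{bx} obtained the first
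global solutions past a given convex blunt wedge. They require a sufficiently
large incoming Mach number, and their shocks tend to the strong oblique shock
at infinity. Recently Elling \cite{el} used a hodograph method to construct, at
every Mach number, some convex blunt wedges whose bow shocks tend to a weak
transonic oblique shock. A curved shock, however, creates variable entropy and
vorticity, which potential flow ignores. The problem for \eqref{euler} is
discussed as open in \cite{bx2}. For attached transonic shocks governed by
\eqref{euler}, see \cite{ccf,fly} and the survey \cite{cf}.

We construct detached shocks for \eqref{euler} with no restriction on $\gamma$
or on the supersonic incoming state. The body is any given blunt wedge with
half-angle below the detachment angle, and we show that this threshold cannot
be raised. The stand-off distance is taken large, but the flow is not close to
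a piecewise constant one: the variations of the shock slope and of the entropy
do not depend on that distance. The same proof gives a full Euler counterpart
of Elling's existence theorem, in which the nose can be prescribed.

In a subsonic flow, the pressure and the flow angle $\theta$ satisfy a first
order elliptic system, and along a shock they lie on the shock polar. Fang, Liu
and Yuan \cite{fly} used this structure to prove uniqueness theorems. The
system degenerates at stagnation points, and the nose of the body is one. We
get past it with the main idea of J.~Chen's paper \cite{chen} on subsonic flows
in a half plane (see also \cite{cdxx}). Once the entropy is regarded as a
function of the stream function $\psi$, the Euler system becomes one equation
for $\psi$. This equation stays uniformly elliptic where the gas stops, and it
can be controlled by barriers even though its lower order term has no sign.

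In \cite{chen} the entropy function is a small datum given in the far field.
Here it is not small and is produced by the unknown shock, so we use both
formulations at once. We introduce a cutoff which makes the first order system
uniformly elliptic and yet preserves the equation for $\psi$, with constants
independent of the cutoff. The first order system controls the shock, and hence
the entropy function. An upper barrier for $\psi$ then shows that the pressure
is high near the nose. Since $(p,\theta)$ is an open mapping, this confines the
whole flow to a subsonic region bounded by the shock polar. Finally, a lower
barrier for $\psi$ rules out further stagnation points when the cutoff is
removed. The use of cutoffs and of quasiconformal mappings in subsonic flow
goes back to Shiffman \cite{sh} and Bers \cite{bers}.

Section 2 formulates the problem and states the results. Section 3 contains the
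reduction and the cutoff. Section 4 gives estimates for a linear problem. In
Section 5 we solve the problem with cutoff by a fixed point argument and
estimate its solutions. In Section 6 we remove the cutoff and prove the
nonexistence statement.

\section{Setup of the Detached Shock Problem}

Fix $\gamma>1$ and a constant state $U_\infty=(m_\infty,0,p_\infty,\rho_\infty)$
with $m_\infty>0$ and Mach number $M_\infty>1$. We recall the classical theory
of oblique shocks; see \cite[Chapter IV]{cofr} and \cite[Section 2.1]{fly}.
Consider a shock $x_1=f(x_2)$ with slope $k=f'$ and with $U_\infty$ on its
left. The Rankine--Hugoniot and entropy conditions hold exactly when
$k^2<M_\infty^2-1$ and the state on the right is a certain smooth function
$\hat U(k)$. This state has the same $B$ as $U_\infty$. Its pressure and flow
angle are given by
\begin{equation}\label{polar}
\begin{aligned}
\hat p(k)&=\frac{p_\infty}{\gamma+1}
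 \Big(\frac{2\gamma M_\infty^2}{1+k^2}-\gamma+1\Big),\\
\tan\hat\theta(k)&=\frac{2k(M_\infty^2-1-k^2)}
 {(\gamma-1)M_\infty^2+2+((\gamma+1)M_\infty^2+2)k^2}.
\end{aligned}
\end{equation}
Its total pressure $\hat P(k)$ and Mach number $\hat M(k)$ are even, and
strictly increasing for $k\ge0$. There are slopes $0<k_d<k_s$ such that
$\hat\theta'>0$ on $[0,k_d)$, $\hat\theta'<0$ for $k>k_d$, and $\hat M(k_s)=1$.
The angle $\theta_d=\hat\theta(k_d)$ is the \emph{detachment angle}. Shocks
with $0<k<k_d$ are called \emph{strong}, and those with $k_d<k<k_s$ are called
\emph{weak transonic}. We put $p_0=\hat p(0)$ and $P_0=\hat P(0)>p_0$.

We shall need the inequality
\begin{equation}\label{angle}
k_s\tan\theta_d<1 .
\end{equation}
The tangential velocity is continuous across the shock, and for $k=k_s$ its
square is at most the squared sonic speed $2(\gamma-1)B/(\gamma+1)$. This gives
the first of the bounds
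\[
k_s^2\le\frac{(\gamma-1)M_\infty^2+2}{2(M_\infty^2-1)},\qquad
\tan^2\theta_d\le
\frac{(M_\infty^2-1)^2}{((\gamma-1)M_\infty^2+2)((\gamma+1)M_\infty^2+2)}.
\]
The second follows from the arithmetic--geometric mean inequality in the
denominator of \eqref{polar}. Multiplying them gives \eqref{angle}.

A \emph{profile} is a function $b\in C^2([0,\infty))$ with $b(0)=0$ and
$b'\ge0$. It describes the body $\{x_1\ge b(|x_2|)\}$, whose nose is the origin
$O$. A \emph{blunt wedge of half-angle} $\omega\in(0,\pi/2)$ is a profile
$b_0\in C^3([0,\infty))$ such that, for some $h>0$,
\[
b_0'(x_2)=\cot\omega\qquad\text{for }x_2\ge h .
\]
We assume neither convexity nor $b_0'(0)=0$. Thus the bodies of \cite{bx} are
included, and so are pointed ones.

Given a profile $b$ and a function $f<b$ with $f(0)=-d$, let
\[
\Om=\{x_2>0,\ f(x_2)<x_1<b(x_2)\}.
\]
Its boundary consists of the shock $S=\{x_1=f(x_2)\}$, the segment
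$\Gamma_0=[-d,0]\times\{0\}$, and the wall $\Gamma=\{x_1=b(x_2)\}$. A
\emph{detached solution past $b$ with stand-off distance $d$} is a pair
\[
f\in C^2([0,\infty)),\qquad
U\in C(\overline\Om)\cap C^1(\overline\Om\setminus\{O\}),
\]
with $f'^2<M_\infty^2-1$ and $p,\rho>0$, such that \eqref{euler} holds in
$\Om$, $\mm$ is tangent to $\Gamma_0\cup\Gamma$, and $U=\hat U(f')$ on $S$.
After reflection in the $x_1$-axis and extension by $U_\infty$ ahead of the
shock, it is an entropy solution in the whole exterior of the body.

For a slope $k_*\in(0,k_s)$ we put $p_*=\hat p(k_*)$ and
$\theta_*=\hat\theta(k_*)$. Our solutions will have the following properties,
where $C,\beta>0$ are independent of $d$.
\begin{itemize}
\item[(a)] $f''>0$, $f'(0)=0$, and $0<k_*-f'(x_2)\le C(d/x_2)^\beta$.
\item[(b)] $M\le\hat M(k_*)<1$ and $p_*\le p\le P_0$ in $\overline\Om$.
\item[(c)] $\mm$ vanishes at $O$ and nowhere else in $\overline\Om$, and
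$0\le\theta\le\pi/2$.
\item[(d)] $|p-p_*|+|\theta-\theta_*|\le C(d/|\xx|)^\beta$ in $\Om$.
\end{itemize}

\begin{theorem}\label{thm-main}
Let $\gamma>1$, $M_\infty>1$, and let $b_0$ be a blunt wedge of half-angle
$\omega$.
\begin{itemize}
\item[(i)] Suppose $\omega<\theta_d$, and define $k_*\in(0,k_d)$ by
$\hat\theta(k_*)=\omega$. There is $d_0$, depending on $\gamma,U_\infty,b_0$,
such that for every $d\ge d_0$ there is a detached solution past $b_0$ with
stand-off distance $d$ which satisfies {\rm(a)--(d)}.
\item[(ii)] Suppose $\omega>\theta_d$. Then there is no detached solution past
$b_0$ for which $M\le1$ and $p$, $1/p$, $1/M$ are bounded near infinity.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm-weak}
Let $\gamma>1$, $M_\infty>1$ and $k_*\in[k_d,k_s)$. Let $b_0$ be a blunt wedge
of half-angle $\omega\in(\theta_d,\arccot k_*)$. For every sufficiently large
$d$ there is a profile $b$ with
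\[
b=b_0\ \text{on }[0,h],\qquad b''\ge0\ \text{on }[h,\infty),\qquad
\lim_{x_2\to\infty}b'=\cot\theta_*,
\]
and a detached solution past $b$ with stand-off distance $d$ which satisfies
{\rm(a)--(d)}.
\end{theorem}

\begin{remark}
The interval for $\omega$ in Theorem \ref{thm-weak} is nonempty by
\eqref{angle}, and $b$ is convex if $b_0$ is. In both theorems the total
pressure takes every value in $[P_0,\hat P(k_*))$. So the flows are rotational,
and the variation of their entropy does not become small as $d\to\infty$.
\end{remark}

\section{Reduction of the Euler System}

Write $\mm=m\ee$, where $\ee=(\cos\theta,\sin\theta)$, and let
$\nn=(-\sin\theta,\cos\theta)$. On flow quantities, the subscripts $s$ and $n$
denote derivatives in the directions $\ee$ and $\nn$. For a $C^1$ flow with
$m>0$, system \eqref{euler} is equivalent to $B_s=P_s=0$ together with
\begin{equation}\label{natural}
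m_s+m\theta_n=0,\qquad p_n=-\frac{m^2}{\rho}\,\theta_s .
\end{equation}
For given $B$, the remaining quantities are functions of $(p,P)$:
\begin{equation}\label{thermo}
\begin{gathered}
\rho=\frac{\gamma P}{(\gamma-1)B}\Big(\frac pP\Big)^{\frac1\gamma},\qquad
M^2=\frac{2}{\gamma-1}\Big(\Big(\frac Pp\Big)^{\frac{\gamma-1}{\gamma}}-1\Big),\\
m^2=\mu(p,P):=\gamma p\rho M^2 .
\end{gathered}
\end{equation}
We use these formulas also for $p>P$, where $M^2$ and $\mu$ are negative. Since
$\mu_p=-2\rho(1-M^2)$, equations \eqref{natural} become
\begin{equation}\label{ptheta0}
(1-M^2)p_s=\gamma pM^2\theta_n,\qquad p_n=-\gamma pM^2\theta_s .
\end{equation}

From now on $B$ has its incoming value. For subsonic flow put $\kappa=1-M^2$
and $V=-m/m_p$. With $\nabla^\perp=(-\partial_{x_2},\partial_{x_1})$, system
\eqref{ptheta0} reads
\begin{equation}\label{ptheta}
\nabla^\perp p=Va\nabla\theta,\qquad
a=(a_{ij})=\kappa\,\ee\otimes\ee+\nn\otimes\nn .
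\end{equation}
Equivalently, $p_s=V\theta_n$ and $p_n=-\kappa V\theta_s$. Suppose in addition
that
\begin{equation}\label{stream}
\nabla\psi=m\nn,\qquad P=\cP(\psi).
\end{equation}
Then $D^2\psi(\ee,\ee)=-m\theta_s$ and
$D^2\psi(\nn,\nn)=m_n=\kappa m\theta_s+mm_P\cP'(\psi)$. Hence
\begin{equation}\label{psi}
a_{ij}\psi_{x_ix_j}=mm_P\,\cP'(\psi).
\end{equation}
This is the stream function equation of \cite{chen}. Its derivation from
\eqref{ptheta} and \eqref{stream} is valid for \emph{any} smooth positive
functions $m(p,P)$ and $\kappa(p,P)$ with $m_p<0$, as long as $V=-m/m_p$. We
use this freedom to cut off the system.

\subsection*{The cutoff}
Let $b_0,\omega,k_*$ be as in Theorem \ref{thm-main}(i) or Theorem
\ref{thm-weak}. In both cases $k_*<\cot\omega$; in the first this follows from
\eqref{angle}. Fix $k_1\in(k_*,k_s)$ with $k_1<\cot\omega$, and set
\[
P_1=\hat P(k_1),\qquad \eta=(P_0-p_0)/4 .
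\]
Fix three smooth functions on $\R$:
\begin{itemize}
\item $\sigma$ is nondecreasing, takes values in $[\hat p(k_1),P_1+1]$, equals
the identity near $[p_*,P_1]$, and is constant near $\pm\infty$;
\item $\tau$ vanishes on $[p_*,P_1]$ and has $\tau'<0$ elsewhere, with
$\tau(p)=e^{-p}$ near $-\infty$ and $\tau(p)=-p$ near $+\infty$;
\item $\varphi'>0$, with $\varphi(t)=e^t$ for $t\le-1$ and $\varphi(t)=t$ for
$t\ge1$.
\end{itemize}
For $p\in\R$, $P\in[P_0,P_1]$ and small $\ve>0$, we now define
\begin{equation}\label{cut}
\begin{gathered}
\tilde\mu=\mu(\sigma(p),P)+\tau(p),\qquad m^2=\ve\varphi(\tilde\mu/\ve),\\
\kappa=1-M^2(\sigma(p),P),\qquad V=-m/m_p .
\end{gathered}
\end{equation}
Unless stated otherwise, positive constants $c,C$ depend only on
$\gamma,U_\infty,b_0,k_*$ and our fixed choices. They do not depend on $\ve$ or
$d$.

We have $M^2(\sigma(p),P)\le\hat M(k_1)^2<1$. Hence $-\tilde\mu_p$ is positive
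and comparable to $1+\tilde\mu_+$, and $\tilde\mu$ has the sign of $P-p$. Also
$\varphi(t)/\varphi'(t)$ is comparable to $1+t_+$, so $V$ is comparable to
$(\ve+\tilde\mu_+)/(1+\tilde\mu_+)$. Since $\tilde\mu_P$ is bounded, we obtain
for small $\ve$
\begin{gather}
c\le\kappa\le C,\qquad c\ve\le V\le C,\qquad |mm_P|\le C,\qquad
|m_P/m|\le C/\ve;\label{cut1}\\
m^2=\tilde\mu\ge c\ \text{ and }\ V\ge c\qquad\text{if }p\le p_0+3\eta;
\label{cut2}\\
V\le C\ve\qquad\text{if }p\ge P.\label{cut3}
\end{gather}
Moreover $m^2\to\tilde\mu_+$ uniformly as $\ve\to0$. Where $p\ge p_*$ and
$\tilde\mu>\ve$, the functions $m,\kappa,V$ have their physical values.

\subsection*{Straightening the shock polar}
We choose a smooth nonincreasing function $\lambda(p)$, equal to $1$ for
$p\ge p_0$ and constant near $-\infty$, such that
$T(k)=\lambda(\hat p(k))\tan\hat\theta(k)$ satisfies
\[
T'>0\ \text{ on }[0,k_*],\qquad T(k_*)=\tan\omega .
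\]
For Theorem \ref{thm-main}(i) we take $\lambda\equiv1$. For Theorem
\ref{thm-weak}, note that the positive part of $-(\log\tan\hat\theta)'$ has
integral $\log(\tan\theta_d/\tan\theta_*)$ over $(0,k_*)$. As
$\omega>\theta_d$, there is a nonnegative $\ell\in C_c^\infty(0,k_1)$ with
\[
\ell>-(\log\tan\hat\theta)'\ \text{ on }(0,k_*],\qquad
\int_0^{k_*}\ell=\log\frac{\tan\omega}{\tan\theta_*}.
\]
We then set $\lambda(\hat p(k))=\exp\int_0^k\ell$ for $0\le k\le k_1$, and
extend $\lambda$ by constants.

Let $K$ be a smooth odd function with $K(\xi)=T^{-1}(\tan\xi)$ on $[0,\omega]$
and $0\le K\le k_1$ on $[0,\pi/2]$. Let $\chi(w)$ be smooth and nonincreasing,
equal to $1$ for $w\le0$ and to $0$ for $w\ge\eta$. We introduce new unknowns
$(w,\xi)$ by
\begin{equation}\label{chart}
\begin{aligned}
p&=p_0+w-\chi(w)\big(p_0-\hat p(K(\xi))\big),\\
\theta&=\arg\big(\lambda(p)\cos\xi+i\sin\xi\big).
\end{aligned}
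\end{equation}
Here $p_w\ge1$, and $\partial\theta/\partial\xi\ge c$ at fixed $p$. So
\eqref{chart} is an orientation preserving diffeomorphism of the strip
$\R\times[-\pi/2,\pi/2]$, and it and its inverse have bounded derivatives. It
commutes with changing the sign of the angle. We always have $p\le p_0+w$, and
\begin{align}
(p,\theta)&=(p_0+w,\xi)&&\text{if }w\ge\eta,\label{chart1}\\
(p,\theta)&=(\hat p,\hat\theta)(K(\xi))&&\text{if }w=0,\ 0\le\xi\le\omega.
\label{chart2}
\end{align}

Let $\mathcal R$ be the rotation by $\pi/2$. In the new unknowns,
\eqref{ptheta} is
\[
(p_w\mathcal R-V\theta_wa)\nabla w=(V\theta_\xi a-p_\xi\mathcal R)\nabla\xi .
\]
The matrix on the left has determinant $p_w^2+\kappa V^2\theta_w^2\ge1$. So
\eqref{ptheta} is equivalent to
\begin{equation}\label{wxi}
\nabla^\perp w=\cA\nabla\xi
\end{equation}
with a smooth matrix function $\cA=\cA(w,\xi,P)$. It satisfies
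\begin{equation}\label{weight}
\cA\zz\cdot\zz\ge cV|\zz|^2,\qquad|\cA|\le CV,\qquad 0<V\le C.
\end{equation}
Indeed, $\cA=Va$ for $w\ge\eta$. For $w\le\eta$ we have $V\ge c$, and for
gradients related by \eqref{wxi},
\[
\nabla^\perp w\cdot\nabla\xi\ge c\,\nabla^\perp p\cdot\nabla\theta
\ge c(|\nabla p|^2+|\nabla\theta|^2)\ge c|\nabla\xi|^2 .
\]
By \eqref{cut2}, $\cA$ is uniformly elliptic and independent of $\ve$ for
$w\le3\eta$.

Finally we scale the stand-off distance to $1$. Put $\delta=1/d$ and
$b_\delta(x_2)=\delta b_0(x_2/\delta)$. After scaling back, the next theorem
gives both Theorem \ref{thm-main}(i) and Theorem \ref{thm-weak}.

\begin{theorem}\label{thm-red}
For every sufficiently small $\delta$ there are a profile $b$ and a detached
solution past $b$ with stand-off distance $1$ which satisfies {\rm(a)--(d)},
with constants independent of $\delta$. On $\Gamma$ we have
$b'=\lambda(p)b_\delta'$. Along $\Gamma$, the factor $\lambda(p)$ is
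nondecreasing, and it equals $1$ for $x_2\le h\delta$.
\end{theorem}

The proof has four steps.
\begin{enumerate}
\item Solve \eqref{wxi} with given coefficients, and find estimates that need
no lower bound for $V$.
\item Solve the free boundary problem with cutoff.
\item Use \eqref{psi} near the nose, and deduce that the solution stays in the
subsonic range.
\item Let $\ve\to0$ and show that $O$ is the only stagnation point.
\end{enumerate}

\section{Estimates of a Linear Problem}

We use the following known results for uniformly elliptic equations in the
plane.
\begin{itemize}
\item[(T1)] Weak solutions of $\nabla\cdot(\cA\nabla u)=0$ with bounded
measurable $\cA$ satisfy the De Giorgi--Nash--Moser local supremum and H\"older
estimates, in the interior and up to a Lipschitz boundary carrying Lipschitz
Dirichlet data \cite[Sections 8.6--8.10]{gt}.
\item[(T2)] If $\cA$ is $C^\alpha$, and the boundary and the Dirichlet data are
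$C^{1,\alpha}$, then $u$ is locally $C^{1,\alpha}$ up to the boundary, with a
bound in terms of these norms and $\sup|u|$ \cite[Corollary 8.36]{gt}.
\item[(T3)] If $u\in C^2(B_R(\xx))$ and $a_{ij}u_{x_ix_j}=F$, then
$|\nabla u(\xx)|\le C(R^{-1}\sup|u|+R\sup|F|)$, where $C$ depends only on the
ellipticity constants \cite[Theorem 12.4]{gt}.
\item[(T4)] A nonconstant $C^1$ map $H$ from a plane domain to $\R^2$ with
$|DH|^2\le C\det DH$ is open \cite[Section 5.5]{aim}.
\end{itemize}

Assume $h\delta\max(1,\cot\omega)\le1/2$. Call a pair $(f,b)$ of Lipschitz
functions \emph{admissible} if
\[
f(0)=-1,\quad b(0)=0,\quad 0\le f'\le k_1,\quad
b_\delta'\le b'\le(\sup\lambda)\,b_\delta' .
\]
Then $\frac12+(\cot\omega-k_1)x_2\le b-f\le C(1+x_2)$. Therefore
\[
X(\yy)=\Big(f(y_2)+\frac{1+y_1}{1+y_2}\,(b-f)(y_2),\ y_2\Big)
\]
maps the fixed polygon $Q=\{y_2>0,\ -1<y_1<y_2\}$ onto $\Om$, fixes $O$, and is
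bi-Lipschitz with uniform constants. We identify functions on $\Om$ and on $Q$
through $X$, and keep the names $S,\Gamma_0,\Gamma$ for the sides of $Q$.
Equation \eqref{wxi} keeps its form, with $\cA$ replaced by
$(\det DX)DX^{-1}\cA\,DX^{-T}$, and \eqref{weight} is preserved. Put
\[
Q'=\overline Q\setminus\{O\},\qquad D_r=Q\cap\{r/2<|\yy|<2r\}.
\]

Since $|b_\delta''|\le C/x_2$, there is a function $\xi^0:Q'\to[0,\pi/2]$ with
$|\nabla\xi^0|\le C/|\yy|$ and
\[
\xi^0=0\ \text{on }\Gamma_0,\qquad
\xi^0=\arccot b_\delta'(y_2)\ \text{on }\Gamma,\qquad
\xi^0=\omega\ \text{for }|\yy|\ge2 .
\]
For a given measurable matrix $\cA(\yy)$ consider the problem
\begin{equation}\label{lin}
\nabla^\perp w=\cA\nabla\xi\ \text{ in }Q,\qquad w=0\ \text{ on }S,\qquad
\xi=\xi^0\ \text{ on }\Gamma_0\cup\Gamma .
\end{equation}
We say that $\cA$ is \emph{$\nu$-elliptic} on a set if
$\cA\zz\cdot\zz\ge\nu|\zz|^2$ and $|\cA|\le1/\nu$ there.

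\begin{lemma}\label{lem-lin}
Let $\cA$ be uniformly elliptic in $Q$. Then \eqref{lin} has a unique solution
in $H^1_{\rm loc}(Q')$ with $\xi$ bounded, and $0\le\xi\le\pi/2$. Moreover, the
following hold with $\alpha\in(0,1)$ and $C$ depending on $\cA$ only through
$\nu$.
\begin{itemize}
\item[(i)] If $\cA$ is $\nu$-elliptic in $Q\cap B_{2R}(\yy)$, where $\yy\in Q'$
and $R\le|\yy|/4$, then the $C^\alpha$ seminorms of $w$ and $\xi$ in
$Q\cap B_R(\yy)$ are at most $CR^{-\alpha}$.
\item[(ii)] If $\cA$ is $\nu$-elliptic for $|\yy|>R\ge2$, then
$|w|+|\xi-\omega|\le C(R/|\yy|)^\alpha$ for $|\yy|\ge8R$.
\end{itemize}
\end{lemma}

\begin{proof}
As $Q$ is simply connected, \eqref{lin} is equivalent to the equation
$\nabla\cdot(\cA\nabla\xi)=0$ with zero conormal derivative on $S$ and
Dirichlet data $\xi^0$ on the other sides. Testing with
$\zeta^2(\xi-\xi^0)$, where $\zeta$ has compact support in $Q'$, gives
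\begin{equation}\label{cacc}
\int\zeta^2|\nabla\xi|^2\le
C\int\big(|\nabla\zeta|^2(\xi-\xi^0)^2+\zeta^2|\nabla\xi^0|^2\big),
\end{equation}
where $C$ depends on the ellipticity on the support of $\zeta$.

For existence, solve the mixed problem in $Q\cap\{1/j<|\yy|<j\}$ by the
Lax--Milgram theorem, with $\xi=\xi^0$ on the two arcs. The maximum principle
gives $0\le\xi\le\pi/2$, and \eqref{cacc} lets us pass to the limit
$j\to\infty$. The difference $u$ of two bounded solutions satisfies
$\int\zeta^2|\nabla u|^2\le C\int|\nabla\zeta|^2$. Logarithmic cutoffs at $O$
and at infinity make the right side tend to zero, so $u=0$.

For (i), reflect $\xi$ evenly across $S$, which removes the conormal boundary.
Then (T1) gives the estimate for $\xi$. Caccioppoli's inequality bounds
$\int|\nabla\xi|^2$ over small discs of radius $R'$ by $C(R'/R)^{2\alpha}$. The
same bound holds for $\nabla w$, and Morrey's lemma gives the estimate for $w$.

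For (ii), let $I(r)=\int_{|\yy|>r}|\nabla\xi|^2$ for $r\ge R$. We use
\eqref{cacc} with a logarithmic cutoff at infinity, and then Poincar\'e's
inequality on circular arcs, which end on $\Gamma$. This gives
\[
I(2r)\le\frac C{r^2}\int_{r<|\yy|<2r}(\xi-\omega)^2
\le C\min\{1,\ I(r)-I(2r)\}.
\]
Hence $I(2R)\le C$ and $I(2r)\le\frac{C}{C+1}I(r)$. After decreasing $\alpha$
we get $I(r)\le C(R/r)^{2\alpha}$ for $r\ge2R$. Poincar\'e's inequality and
(T1) give the bound for $\xi-\omega$. The proof of (i), applied to
$\xi-\omega$, then bounds the oscillation of $w$ on $|\yy|=r$ by
$C(R/r)^\alpha$. This arc ends on $S$, where $w=0$.
\end{proof}

The next estimates survive when the cutoff is removed. The proof combines the
Courant--Lebesgue argument with Stampacchia's truncation.

\begin{lemma}\label{lem-deg}
In Lemma \ref{lem-lin}, suppose that \eqref{weight} holds for some function
$V(\yy)$. Then, with constants independent of $\inf V$,
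\begin{gather}
\int_{D_r}\frac{|\nabla w|^2}{V}+\int_{Q\cap\{|\yy|>1\}}\frac{|\nabla w|^2}{V}
\le C\qquad(r>0),\label{energy}\\
\osc_{Q\cap B_{t|\yy|}(\yy)}w\le C|\log t|^{-1/2}\qquad
(\yy\in Q',\ 0<t\le c),\label{modulus}\\
|w|\le\eta\qquad\text{for }|\yy|\ge R_0,\label{far}
\end{gather}
where $R_0$ is also such a constant.
\end{lemma}

\begin{proof}
{\bf Part 1.} Testing as in \eqref{cacc} and using \eqref{weight}, we get
\[
\int\zeta^2V|\nabla\xi|^2\le C\int\big(|\nabla\zeta|^2+\zeta^2|\nabla\xi^0|^2\big).
\]
Since $|\nabla w|\le CV|\nabla\xi|$, this gives \eqref{energy}. We also note
that
\begin{equation}\label{coerc}
\nabla^\perp w\cdot\nabla\xi\ge cV^{-1}|\nabla w|^2\ge c|\nabla w|^2 .
\end{equation}

{\bf Part 2.} Reflect across $\Gamma_0$, with $w$ even and $\xi,\xi^0$ odd. Let
$r=|\yy|$. For small $t$ and $tr<R<\sqrt t\,r$, the disc $B_R(\yy)$ meets at
most one side of the doubled polygon. Let $D$ be the part of the disc inside
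the polygon, and $\gamma_R$ the circular part of $\partial D$, which is
connected. By the Cauchy--Schwarz inequality and \eqref{energy},
\[
\int_{tr}^{\sqrt t\,r}\big(\osc_{\gamma_R}w\big)^2\,\frac{dR}R\le C .
\]
Fix $R$ with $\osc_{\gamma_R}w\le C|\log t|^{-1/2}$.

For $l\ge\max_{\gamma_R}w$, let $v=(w-l)_+$ in $D$, and let $Y(l)$ be the area
of $\{v>0\}$. The function $v$ vanishes on $\gamma_R$. It also vanishes on $S$
if the disc meets $S$, for then $l\ge0$. On the rest of $\partial D$ we have
$\xi=\xi^0$. Hence $\int_D\nabla^\perp v\cdot\nabla(\xi-\xi^0)=0$, and
\eqref{coerc} gives
\[
\int_D|\nabla v|^2\le\frac Cr\int_D|\nabla v|,\qquad\text{so that}\qquad
\int_D|\nabla v|\le\frac Cr\,Y(l).
\]
The Sobolev inequality $\|v\|_{L^2}\le C\|\nabla v\|_{L^1}$ in a half plane now
yields
\[
(l'-l)\,Y(l')^{1/2}\le C_1Y(l)/r\qquad(l'>l).
\]
Raising $l$ by $2C_1Y(l)^{1/2}/r$ thus reduces $Y^{1/2}$ by at least half. By
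iteration, $w\le\max_{\gamma_R}w+CR/r$ in $D$. The lower bound is proved in the
same way. Since $R/r\le\sqrt t$, we obtain \eqref{modulus}.

{\bf Part 3.} The arcs $|\yy|=R>2$ end on $S$. By \eqref{energy} and the same
averaging, $|w|\le\eta$ on one of them with $R\le R_0$. Outside this arc let
$v=(\pm w-\eta)_+$. By Lemma \ref{lem-lin}(ii), $v$ has bounded support. As
$\nabla\xi^0=0$ there, the identity of Part 2 gives $\nabla v=0$. This proves
\eqref{far}.
\end{proof}

\section{Nonlinear Problem with Cutoff}

Let $j_\ve$ be a standard even mollifier supported in $[-\ve,\ve]$. The
boundaries and the total pressure will be determined by
\begin{gather}
f'=K(\xi)\ \text{ on }S,\qquad b'=\lambda(p)b_\delta'\ \text{ on }\Gamma,
\label{update}\\
\cP=j_\ve*\cP^0,\qquad\cP^0(t)=\hat P\big(f'(|t|/m_\infty)\big).\label{defP}
\end{gather}
Note that $\cP$ is smooth and even, with values in $[P_0,P_1]$.

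\begin{lemma}\label{lem-fix}
For all small $\ve$ there are an admissible pair $(f,b)$ and functions
\[
w,\xi\in C^1(\overline\Om\setminus\{O\}),\qquad
\psi\in C^2(\overline\Om\setminus\{O\})\cap C(\overline\Om),
\]
with $0\le\xi\le\pi/2$, which satisfy \eqref{stream}, \eqref{wxi},
\eqref{update}, \eqref{defP} and the boundary conditions in \eqref{lin}. Here
$m,\kappa,V$ are given by \eqref{cut} and $p,\theta$ by \eqref{chart}.
Moreover \eqref{psi} holds, and
\begin{equation}\label{psibd}
\psi=0\ \text{ on }\Gamma_0\cup\Gamma,\qquad 0\le\psi\le Cx_2\ \text{ in }\Om.
\end{equation}
\end{lemma}

\begin{proof}
{\bf Part 1: the fixed point.} Let $(w,\xi)$ be continuous on $Q'$, with
$0\le\xi\le\pi/2$. Its traces define an admissible pair by \eqref{update}, and
hence define $X$ and $\cP$. With $m=m(p,\cP(\psi))$, we define $\psi$ first on
$S$ and then along horizontal lines, by the ordinary differential equations
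\begin{gather}
\frac{d}{dx_2}\psi(f(x_2),x_2)=m(\cos\theta-f'\sin\theta),\qquad\psi(-1,0)=0,
\label{ode1}\\
\psi_{x_1}=-m\sin\theta .\label{ode2}
\end{gather}
The right sides are continuous. They are bounded and Lipschitz in $\psi$,
locally uniformly in $\xx\ne O$. So $\psi$ is well defined and continuous on
$Q'$. Transfer $\cA(w,\xi,\cP(\psi))$ to $Q$, and let $\mathcal T(w,\xi)$ be
the solution of \eqref{lin} with this matrix.

By \eqref{cut1} and \eqref{weight}, the matrix is $c\ve$-elliptic whatever
$(w,\xi)$ is. Let $\Sigma$ be the set of pairs with $0\le\xi\le\pi/2$ that
satisfy the boundary conditions in \eqref{lin} and the bounds of Lemma
\ref{lem-lin}(i) for $\nu=c\ve$. This set is convex, it is compact for locally
uniform convergence on $Q'$, and $\mathcal T$ takes its values in $\Sigma$.

If a sequence converges in $\Sigma$, the corresponding $X$, $DX$ and $\psi$
converge pointwise in $Q$, and so do the matrices. The images are bounded in
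$H^1_{\rm loc}(Q')$ by \eqref{cacc}, so each of their limit points solves the
limiting linear problem. By uniqueness, $\mathcal T$ is continuous. The
Schauder--Tychonoff theorem gives a fixed point.

{\bf Part 2: regularity.} At the fixed point, $(w,\xi)$ is locally $C^\alpha$
away from $O$. Hence so are $f'$, $b'$, $\psi$ (by Gronwall's inequality) and
$\cA$. Equation \eqref{wxi} persists under reflection across $\Gamma_0$, with
$w,P$ even and $\xi$ odd. The reflected shock is $C^{1,\alpha}$ because
$f'(0)=K(0)=0$. From \eqref{wxi},
\begin{equation}\label{second}
\nabla\cdot(\cA\nabla\xi)=0,\qquad
\nabla\cdot\Big(\frac{\cA^T}{\det\cA}\nabla w\Big)=0 .
\end{equation}
Apply (T2) to $w$ near the shock, and to $\xi$ elsewhere. Either gradient
determines the other through \eqref{wxi}. So $(w,\xi)$ is locally
$C^{1,\alpha}$ in $\overline\Om\setminus\{O\}$.

{\bf Part 3: $\psi$ is a stream function.} By differentiable dependence in
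\eqref{ode1} and \eqref{ode2}, both $\psi$ and $\psi_{x_1}$ are $C^1$. Let
$u=\psi_{x_2}-m\cos\theta$. Then $u=0$ on $S$, and $\psi_s=u\sin\theta$. Since
$p_s=V\theta_n$ and $V=-m/m_p$,
\[
u_{x_1}=-\nabla\cdot(m\ee)=-(m_pp_s+m\theta_n)-m_P\cP'\psi_s
=-(m_P\cP'\sin\theta)\,u .
\]
Hence $u=0$. This proves \eqref{stream}. It follows that $\psi$ is $C^2$ away
from $O$ and satisfies \eqref{psi}.

On $S$ we have $p\ge\hat p(k_1)$, so $m\le C$ and $\psi\le Cx_2$ there. As
$\psi_{x_1}\le0$, the last bound holds in $\Om$. On $\Gamma_0$ we have
$\theta=0$, so $\psi=0$ and $m=\psi_{x_2}\le C$. On $\Gamma$ we have
$\cot\theta=\lambda(p)\cot\xi=b'$, so $\psi$ is constant there.

By Lemma \ref{lem-lin}(i) and \eqref{cut1}, the oscillation of $\log m$ on
$D_r$ has a bound that depends on $\ve$ but not on $r$. Since $m\le C$ on
$\Gamma_0$, the function $m=|\nabla\psi|$ is bounded near $O$. So $\psi$ is
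continuous at $O$ and vanishes on $\Gamma$. Finally, $\psi_{x_1}\le0$ gives
$\psi\ge0$.
\end{proof}

\begin{lemma}\label{lem-unif}
There are $\delta_0,r_0>0$ and $\alpha,\beta\in(0,1)$ such that, for
$\delta\le\delta_0$ and small $\ve$, the solutions of Lemma \ref{lem-fix}
satisfy
\begin{gather}
\|f'\|_{C^{1,\alpha}([0,\infty))}+\|\cP\|_{C^{1,\alpha}(\R)}\le C,\qquad
|\cP'(t)|\le C|t|,\label{u1}\\
w\ge2\eta\quad\text{for }0<|\xx|\le r_0,\label{u2}\\
w\ge0\ \text{ everywhere},\qquad\xi\le\omega\ \text{ where }w<2\eta,\label{u3}\\
|w|+|\xi-\omega|\le C|\xx|^{-\beta}\quad\text{for }|\xx|\ge1 .\label{u4}
\end{gather}
The part of $\Gamma$ with $x_2\le h\delta$ lies in $B_{r_0}(O)$.
\end{lemma}

\begin{proof}
{\bf Part 1: the shock.} Since $w=0$ on $S$, estimate \eqref{modulus} gives
$|w|\le\eta$ within a fixed distance of $S$. There $\cA$ is uniformly elliptic
and independent of $\ve$, and $|\nabla\psi|=m\le C$. Lemma \ref{lem-lin}(i)
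bounds $(w,\xi)$ in $C^\alpha$ near $S$, uniformly in $\ve$ and $\delta$. So
$f'$, $\cP$, and the coefficients $\cA(w,\xi,\cP(\psi))$ near $S$ are uniformly
$C^\alpha$. By (T2), applied after reflection as above, $(w,\xi)$ is uniformly
$C^{1,\alpha}$ near $S$. This gives the first bound in \eqref{u1}.

As $\hat P'(0)=0$ and $f'(0)=0$, we also get $|(\cP^0)'(t)|\le C|t|$. For
$|t|\ge\ve$ this passes directly to $\cP$. For $|t|\le\ve$ we use $\cP'(0)=0$
and $|\cP''|=|j_\ve'*(\cP^0)'|\le C$.

{\bf Part 2: the nose.} By \eqref{psi}, \eqref{cut1} and \eqref{u1},
\begin{equation}\label{psiineq}
|a_{ij}\psi_{x_ix_j}|\le C\min(1,\psi),
\end{equation}
and $(a_{ij})$ is elliptic uniformly in $\ve$ and $\delta$. Since $b'\le C$,
the domain lies in a fixed sector $\{x_2>0,\ x_1<Cx_2\}$ of opening less than
$\pi$. Choose a vector $\zz$ with $\zz\cdot\xx\ge2|\xx|$ in this sector, and
put
\[
g=\zz\cdot\xx-|\xx|\ge|\xx|,\qquad v=g^{1+\alpha_0}.
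\]
We have $a_{ij}g_{x_ix_j}\le-c/|\xx|$ and $|\nabla g|\le C$. For a small fixed
$\alpha_0\in(0,1)$ it follows that
\[
a_{ij}v_{x_ix_j}
=(1+\alpha_0)g^{\alpha_0}\Big(a_{ij}g_{x_ix_j}
 +\alpha_0\frac{a_{ij}g_{x_i}g_{x_j}}{g}\Big)\le-c|\xx|^{\alpha_0-1}.
\]
On $\Gamma_0\cup\Gamma$ we have $\psi=0$. On the rest of the boundary of
$\Om\cap B_1(O)$ we have $\psi\le C$ and $v\ge c$. The maximum principle gives
\[
0\le\psi\le C|\xx|^{1+\alpha_0}\qquad\text{in }\Om\cap B_1(O).
\]

Let $\xx\in\overline\Om$ with $0<|\xx|\le c$, and let $t$ be small. As $\Om$ is
uniformly Lipschitz, there is a point $\xx'$ with $|\xx'-\xx|\le t|\xx|$ and
$B_{ct|\xx|}(\xx')\subset\Om$. By (T3) and \eqref{modulus},
\begin{equation}\label{nose}
m(\xx')\le Ct^{-1}|\xx|^{\alpha_0},\qquad
|w(\xx)-w(\xx')|\le C|\log t|^{-1/2}.
\end{equation}
Fix $t$ so that the second bound is at most $\eta$. If $|\xx|\le r_0$ and $r_0$
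is small, the first bound and \eqref{cut2} force $p(\xx')>p_0+3\eta$. Then
$w(\xx')>3\eta$, and \eqref{u2} follows.

The number $r_0$ does not depend on $\delta$. We choose $\delta_0$ so that
$\Gamma\cap\{x_2\le h\delta\}\subset B_{r_0}(O)$ for $\delta\le\delta_0$.

{\bf Part 3: the range of the solution.} For fixed $\ve$, the map $H=(w,\xi)$
is nonconstant and satisfies $|DH|^2\le C(\ve)\det DH$. By (T4) it is open. Let
$D=\Om\setminus\overline{B_{r_0}(O)}$. By Lemma \ref{lem-lin}(ii), $H$ tends to
$(0,\omega)$ at infinity. So $H(D)$ is a bounded open set, and its boundary
lies in $H(\partial D)\cup\{(0,\omega)\}$. By the boundary conditions and
Part 2, this boundary is contained in
\[
Z=\{w=0\}\cup\{\xi=0\}\cup\{\xi=\omega\}\cup\{w\ge2\eta\}.
\]
Each component of $\R^2\setminus Z$ is therefore contained in $H(D)$ or
disjoint from it. The only bounded component is the rectangle
$(0,2\eta)\times(0,\omega)$. Hence the open set $H(D)\cap\{w<2\eta\}$ lies in
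the closure of this rectangle. Together with \eqref{u2}, this proves
\eqref{u3}.

{\bf Part 4: the far field.} By \eqref{far}, $\cA$ is elliptic uniformly in
$\ve$ and $\delta$ for $|\yy|\ge R_0$. Lemma \ref{lem-lin}(ii) gives \eqref{u4}
for large $|\xx|$. In the remaining range, $w$ is bounded by \eqref{modulus}
and the condition $w=0$ on $S$.
\end{proof}

From \eqref{u3}, \eqref{chart} and \eqref{update} we obtain
\begin{equation}\label{range}
0\le f'\le k_*,\qquad p\ge p_*,\qquad P_0\le P\le\hat P(k_*),\qquad m\le C .
\end{equation}
So the modification at low pressure is never active. It remains to remove the
one at stagnation.

\section{Detached Shocks for the Euler System}

\begin{proof}[Proof of Theorem \ref{thm-red}]
Fix $\delta\le\delta_0$. We attach the index $\ve$ to the solutions of Lemma
\ref{lem-fix}, and compare them on $Q$.

{\bf Part 1: the limit.} By \eqref{u1}, along a sequence $\ve\to0$ we have
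$f_\ve\to f$ in $C^2_{\rm loc}$ and $\cP_\ve\to\cP$ in $C^1_{\rm loc}$, where
\begin{equation}\label{limP}
\cP(t)=\hat P\big(f'(|t|/m_\infty)\big).
\end{equation}
By \eqref{range} and \eqref{modulus}, we may assume that $\psi_\ve\to\psi$ and
$w_\ve\to w$ locally uniformly on $Q'$. By Lemma \ref{lem-lin}(i), we may also
assume that $\xi_\ve$ converges locally uniformly on $\{w<3\eta\}$. In view of
\eqref{chart1}, it follows that
\[
p_\ve\to p,\qquad P_\ve\to P=\cP(\psi),\qquad
m_\ve\to m=\sqrt{\tilde\mu(p,P)_+}
\]
locally uniformly on $Q'$, and that $b_\ve'\to b'=\lambda(p)b_\delta'$. The
function $\psi$ is Lipschitz with $|\nabla\psi|\le m$ almost everywhere, and it
satisfies \eqref{psibd}.

Let $G=\{p<P\}=\{m>0\}$. This set is relatively open in
$\overline\Om\setminus\{O\}$ and contains $\{w\le3\eta\}$. On a compact subset
of $G$, for small $\ve$, the functions in \eqref{cut} have their physical
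values and $V_\ve$ has a positive lower bound. Lemma \ref{lem-lin}(i) and
Part 2 of the proof of Lemma \ref{lem-fix} then bound $(w_\ve,\xi_\ve)$ in
$C^{1,\alpha}$ there, with exponent and bound independent of $\ve$. So, along a
subsequence, the limit is locally $C^{1,\alpha}$ in $G$ and satisfies
\eqref{ptheta0} and \eqref{stream}.

Define $\rho$ by \eqref{thermo}. Then $U=(m\ee,p,\rho)$ solves \eqref{euler}
and the slip condition in $G$, and $0\le\theta\le\pi/2$. Also $b\in C^2$,
because $\lambda(p)=1$ near $O$ and near every point outside $G$.

{\bf Part 2: the jump conditions.} By \eqref{u3} and \eqref{chart2}, we have
$p=\hat p(f')$ and $\theta=\hat\theta(f')$ on $S$. The function
$u(x_2)=\psi(f(x_2),x_2)$ solves
\[
u'=\sqrt{\mu(\hat p(f'),\cP(u))}\,
\big(\cos\hat\theta(f')-f'\sin\hat\theta(f')\big),\qquad u(0)=0 .
\]
By \eqref{limP} and the conservation of mass across an oblique shock,
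$m_\infty x_2$ solves the same problem. The right side is Lipschitz in $u$, so
$u=m_\infty x_2$. Hence $P=\hat P(f')$, and therefore $U=\hat U(f')$ on $S$.

{\bf Part 3: convexity.} In $G$, the function $w\ge0$ solves the second
equation in \eqref{second}, whose coefficients are now locally $C^{1,\alpha}$.
By the strong maximum principle, $\{w=0\}\cap\Om$ is open. It is also closed in
$\Om$, so it is empty by \eqref{u2}. Hopf's lemma gives $w_{x_1}>0$ on $S$; at
$(-1,0)$ we apply it after reflection. Since $\nabla w=w_{x_1}(1,-f')$ on $S$,
\[
0<\nabla^\perp w\cdot\nabla\xi=w_{x_1}(\xi_{x_2}+f'\xi_{x_1}).
\]
Thus $\xi$ has positive derivative along $S$. As $K'>0$ on $[0,\omega]$, we get
$f''>0$. In particular,
\begin{equation}\label{Pbig}
\cP(t)>P_0\qquad\text{for }t>0 .
\end{equation}

Near a point of $\Gamma$ where $w<2\eta$, we have $\xi\le\omega$, with equality
on $\Gamma$. So $\nabla\xi=\xi_{x_1}(1,-b')$ with $\xi_{x_1}\ge0$, and
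\[
c|\nabla w|^2\le\nabla^\perp w\cdot\nabla\xi=-\xi_{x_1}(w_{x_2}+b'w_{x_1}).
\]
Hence $w$ and $p$ have nonpositive derivatives along $\Gamma$ at such a point.
Where $w>\eta$ we have $\lambda(p)=1$. Thus $\lambda(p)$ is nondecreasing along
$\Gamma$. By Lemma \ref{lem-unif}, it equals $1$ for $x_2\le h\delta$.

{\bf Part 4: the upper bound for the pressure.} We first show that $p\le P$. On
a closed disc in $\Om\cap\{p>P\}$, for small $\ve$, we have $w_\ve=p_\ve-p_0$,
and $V_\ve\le C\ve$ by \eqref{cut3}. By \eqref{energy}, $\nabla p_\ve\to0$ in
$L^2$ of the disc, so $p$ is constant there. Since $m=0$, the functions $\psi$
and $P$ are constant there too. So $p-P$ is a positive constant on each
component of $\Om\cap\{p>P\}$. Such a component is closed in $\Om$, and hence
equals $\Om$. This is impossible, because $p<P$ near $S$.

Now $P=P_0$ on $\Gamma_0\cup\Gamma$, and $P\to P_0$ at $O$. Also $w=0$ on $S$,
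and $w\to0$ at infinity. So for each $l>4\eta=P_0-p_0$, the set $\{w>l\}$ has
compact closure in $\Om$. Each $w_\ve$ obeys the maximum principle by
\eqref{second}, so this set is empty. Therefore $p\le P_0$.

{\bf Part 5: stagnation points.} Suppose that $B_R(\zz)\subset\Om$ and that
$\psi>0$ on $\overline{B_{R/2}(\zz)}$. For $3R/4<R'<R$ let
\[
v=e^{-\Lambda|\xx-\zz|^2}-e^{-\Lambda R'^2}.
\]
Take $\Lambda$ large, independently of $\ve$ and $R'$, so that
$a^\ve_{ij}v_{x_ix_j}\ge Cv$ in $R/2<|\xx-\zz|<R'$, where $C$ is the constant
in \eqref{psiineq}. For small $\ve$, the comparison principle gives
$\psi_\ve\ge c_0v$ in this annulus, with $c_0>0$ independent of $\ve$ and $R'$.
Letting $\ve\to0$ and $R'\to R$, we find $c_1>0$ such that
\begin{equation}\label{hopf}
\psi\ge c_1(R-|\xx-\zz|)\qquad\text{in }B_R(\zz).
\end{equation}

The set $\{\psi>0\}$ is nonempty by Part 2. Suppose it had a boundary point in
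$\Om$. Choose $\zz$ in the set close to that point, and let $R$ be $3/2$ times
the distance from $\zz$ to $\{\psi=0\}$. This contradicts \eqref{hopf}. So
$\psi>0$ in $\Om$. By \eqref{Pbig} and Part 4, $p\le P_0<P$ in $\Om$, that is,
$\Om\subset G$.

At a point of $(\Gamma_0\cup\Gamma)\setminus(S\cup\{O\})$, apply \eqref{hopf}
to an interior tangent disc. Since $\psi$ vanishes at the point,
$|\nabla\psi|\le m$, and $m$ is continuous, we get $m>0$ there. As
$S\subset G$, we conclude that $G=\overline\Om\setminus\{O\}$.

Estimate \eqref{nose} passes to the limit. For fixed $t$ it gives
$m(\xx')\to0$ as $\xx\to O$. Hence $p(\xx')\to P_0$ and $w(\xx')\to4\eta$.
Since $t$ is arbitrarily small, $w(\xx)\to4\eta$. So $p\to P_0$ and $m\to0$ at
$O$. Thus $U$ is continuous at $O$, with $\mm(O)=0$.

We have obtained a detached solution with property (c). Property (b) follows
from \eqref{range}, \eqref{thermo} and Part 4. Properties (a) and (d) follow
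from Part 3 and \eqref{u4}, because $K(\omega)=k_*$ and \eqref{chart} maps
$(0,\omega)$ to $(p_*,\theta_*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}(ii)]
Suppose there is such a solution. In this proof, constants may depend on it.
Choose $R\ge h$ so that $p\le C$ and $\gamma pM^2\ge c$ for $x_2\ge R$. There
$b_0-f\le Cx_2$, since $f'$ is bounded. Choose the continuous branch of
$\theta$ on this part of $\overline\Om$ that equals $\hat\theta(f')$ on $S$. On
$\Gamma$ it is a constant congruent to $\omega$ modulo $\pi$. So $\theta$
changes by at least $\omega-\theta_d$ along each horizontal segment, and
\begin{equation}\label{infinite}
\int_{\Om\cap\{x_2>2R\}}|\nabla\theta|^2
\ge\int_{2R}^\infty\frac{(\omega-\theta_d)^2}{Cx_2}\,dx_2=\infty .
\end{equation}

On the other hand, \eqref{ptheta0} and $0\le1-M^2\le1$ give
\[
\nabla^\perp p\cdot\nabla\theta=p_s\theta_n-p_n\theta_s
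\ge\gamma pM^2|\nabla\theta|^2 .
\]
For $R'>2R$, let $\zeta(x_2)$ be piecewise linear, equal to $1$ on $[2R,R']$
and to $0$ outside $[R,2R']$. Then $\int_\Om|\nabla\zeta|^2\le C$, uniformly in
$R'$. By Stokes' theorem,
\[
c\int_\Om\zeta^2|\nabla\theta|^2\le
\Big|\int_S\zeta^2p\,d\theta\Big|+C\int_\Om\zeta|\nabla\zeta||\nabla\theta| .
\]
On $S$ we have $p\,d\theta=dF(f')$, where
$F(k)=\int_0^k\hat p\,\hat\theta'$ is bounded. After an integration by parts,
the boundary term is at most $2\sup|F|$. Hence
$\int_\Om\zeta^2|\nabla\theta|^2\le C$. Letting $R'\to\infty$ contradicts
\eqref{infinite}.
\end{proof}

\begin{remark}
Several questions are not settled here. We do not prove uniqueness for a given
stand-off distance, and Theorem \ref{thm-main} leaves out the single angle
$\omega=\theta_d$. The condition $d\ge d_0$ serves to place the curved part of
the wedge inside the region where the barrier forces high pressure. For smaller
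$d$, the gas may become supersonic along that part, and our argument does not
apply. In Theorem \ref{thm-weak} the nose and the limiting shock are
prescribed, but the rest of the wall is determined with the flow, through
$b'=\lambda(p)b_0'$. A bow shock of weak type past a completely prescribed body
is not obtained.
\end{remark}

\end{document}
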